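\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\def\noi{\noindent}
\def\z{{\mathbb Z}}
\def\q{{\mathbb Q}}
\def\ff{{\mathbb F}}
\def\Cor{\mathrm{Cor}}
\def\Res{\mathrm{Res}}
\def\Fil{\mathrm{Fil}}
\newcommand{\sect}[1]{\vspace{12mm}\centerline{\textbf{#1}}\vspace{7mm}}
\newcommand{\head}[1]{\vspace{5mm}\noi\textbf{#1}}

\begin{document}

\centerline{\large\textbf{The Tate conjecture and Kato complexes over $\overline{\ff}_p$}}

\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d$ over the algebraic closure of a finite field of odd characteristic. The top Galois cohomology groups of its residue fields form a complex of Kato type. Assuming the Tate conjecture for divisors on surfaces, we prove that this complex, with coefficients $\z/2^r$, is exact in all degrees $\geq 3$. Under the same assumption it follows that the unramified cohomology of degree $d$ vanishes for every $d\geq 3$, that all higher Chow groups of one-cycles with these coefficients are finite, and that $d$-fold Pfister forms over the function field of $X$ satisfy a Hasse principle for $d\geq 3$.
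\end{abstract}

\noi{\small 2020 Mathematics Subject Classification: 14F20, 14C25, 14G15, 11E81\\
Keywords: Kato homology, unramified cohomology, Tate conjecture, Hasse principle}

\sect{\S 0 Introduction}

This paper concerns a higher-dimensional phenomenon in the Galois cohomology of function fields over $k=\overline{\ff}_p$. Let $n$ be prime to $p$. For a variety $X$ over $k$, let $X_a$ be the set of points of dimension $a$. The residue maps give a complex
$$
\cdots\to\bigoplus_{x\in X_a}H^a(k(x),\z/n)\to\bigoplus_{x\in X_{a-1}}H^{a-1}(k(x),\z/n)\to\cdots\to\bigoplus_{x\in X_0}\z/n,
\leqno(0.1)
$$
see \cite{BO}, \cite{Ka}. We write $KH_a(X,\z/n)$ for its homology at the term indexed by $X_a$.

Let $X$ be connected, smooth and projective of dimension $d$, with function field $F$. Then $KH_d(X,\z/n)$ is the unramified cohomology $H^d_{nr}(F,\z/n)$. For a curve this is the $n$-torsion of the Jacobian, and for a surface it is the $n$-torsion of the Brauer group. Both are non-zero in general. From dimension three on, one may hope for a Hasse principle.

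\head{Question 1} Is $H^d_{nr}(F,\z/n)=0$ for $d\geq 3$?

\head{Question 2} Is $KH_a(X,\z/n)=0$ for all $a\geq 3$?

\vspace{5mm}
Question 2 is the analogue over $k$ of Kato's conjecture over finite fields \cite{Ka}, which is known for $n$ prime to $p$ by Kerz--Saito \cite{KS} and Jannsen \cite{Ja}. The ground field matters. Over $\mathbb C$, Gabber showed that $H^d_{nr}$ can be non-zero in every dimension (appendix to \cite{CT2}), and by \cite{To} it can be infinite for $d=3$.

For $d=3$, Question 1 is the geometric form of a question of Colliot-Th\'el\`ene and Kahn \cite{CTK}. Parimala and Suresh treated conic bundles \cite{PS}, and the results of Tian and Xu \cite{TX} answer Question 2 for $a=3$ when $X$ is separably rationally connected. Results for general varieties depend on the following hypothesis.

\medskip
\noi\textbf{(T)} For every smooth projective surface $S$ over a finite field of characteristic $p$, the Galois invariants of $H^2(S_k,\q_\ell(1))$ are spanned by divisor classes, for $\ell\neq p$.
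\medskip

\noi Under (T), Schoen proved the integral Tate conjecture for one-cycles over $k$ \cite{Sc}. Recently Scavia and Suzuki \cite{SS} obtained vanishing results for unramified cohomology of degree 3 over finite fields, using (T) and a lifting hypothesis. We know of no general result for $d\geq 4$ or $a\geq 4$, even under (T). We prove:

\head{Theorem 0.1} Let $p$ be odd and assume (T). Then $H^d_{nr}(F,\z/2^r)=0$ for every function field $F$ in $d\geq 3$ variables over $k$ and every $r\geq 1$.

\head{Theorem 0.2} Let $p$ be odd and assume (T). Then $KH_a(X,\z/2^r)=0$ for every smooth projective variety $X$ over $k$, every $a\geq 3$ and every $r\geq 1$.

\vspace{5mm}
There is no restriction on the dimension or the geometry of $X$, and $X$ need not lift to characteristic zero. The theorems fall short of a full answer to Questions 1 and 2 in two respects: they are conditional on (T), and they concern only the prime 2 (see Remark 3.5).

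\head{Corollary 0.3} Let $p$ be odd, assume (T), and let $n=2^r$. For $X$ smooth projective of dimension $d$ over $k$, the cycle map
$$
CH_1(X,i;\z/n)\longrightarrow H^{2d-2-i}(X,\z/n(d-1))
$$
is bijective for $i\geq 1$ and injective for $i=0$. The groups $CH_1(X,i;\z/n)$ are finite for every quasi-projective variety $X$ over $k$ and every $i$.

\head{Corollary 0.4} In the situation of Theorem 0.1, a quadratic form in $I^d(F)$ which is hyperbolic over the completions of $F$ at all divisorial valuations is hyperbolic. In particular, a $d$-fold Pfister form which is isotropic over these completions is isotropic.

\vspace{5mm}
The last statement should be compared with the counterexamples of Auel and Suresh \cite{AS} over other algebraically closed fields.

The proof of Theorem 0.1 rests on two opposite properties of the corestriction. In \S1 we show that it is zero on $H^d_{nr}$ for a suitable finite extension $F'/F$, by a decomposition of the diagonal modulo 2 in the manner of Bloch and Srinivas \cite{BS}. In \S3 we show that it is surjective for quadratic extensions, and hence for all finite extensions.

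For the surjectivity we use Gabber's alterations and a device of Jannsen (\cite{Ja} \S2): after an ample hypersurface is removed, all boundary strata are affine, and the Leray spectral sequence vanishes above the diagonal. This lifts an unramified class to a class whose only obstructions to being unramified lie on certain surfaces in the removed hypersurface. We then move the hypersurface until these obstructions are divisor classes. That this can be done is shown in \S2. The idea of producing Tate classes from orthogonal monodromy and Chebotarev's theorem is Schoen's \cite{Sc}. We need it on several surfaces and their double covers at once, and we compute the monodromy by Katz's method of moments \cite{Kat}. In \S4 we deduce Theorem 0.2 by a Lefschetz induction of the kind used in \cite{Ja} and \cite{KS}.

From now on $p$ is odd, and all cohomology and homology groups have coefficients $\z/2$ unless stated otherwise. We write $H_a$ for \'etale Borel--Moore homology. A cohomology class on an irreducible variety is \emph{generically zero} if it vanishes on a dense open subset.

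\sect{\S 1 Reduction to a norm principle for quadratic extensions}

Let $F$ be a function field in $d$ variables over $k$. A discrete valuation of $F/k$ is \emph{divisorial} if its residue field has transcendence degree $d-1$. Let $H^d_{nr}(F)\subseteq H^d(F)$ be the group of classes with zero residue at all divisorial valuations. If $F$ has a smooth projective model $X$, then $H^d_{nr}(F)=KH_d(X)$ (\cite{CT1} 4.1.1).

For a finite extension $F'/F$ and a divisorial valuation $v$ of $F$ one has
$$
\partial_v\circ\Cor_{F'/F}=\sum_{w\mid v}\Cor_{k(w)/k(v)}\circ\partial_w,
\leqno(1.1)
$$
see \cite{Ro} \S1. Thus $\Cor$ preserves unramified classes, and so does $\Res$. If $[F':F]$ is odd, then $\Cor\circ\Res$ is the identity.

\head{Theorem 1.1} (Gabber, \cite{ILO} X 2.1) Let $X$ be an integral projective variety over $k$, and let $Z\subsetneq X$ be closed. There is a generically finite surjective morphism $X'\to X$ of odd degree such that $X'$ is connected, smooth and projective, and the preimage of $Z$ is the support of a simple normal crossing divisor.

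\head{Proposition 1.2} Let $X$ be connected, smooth and projective of dimension $d\geq 1$, and let $F=k(X)$. There is a finite extension $F'/F$ for which $\Cor:H^d_{nr}(F')\to H^d_{nr}(F)$ is zero.

\head{Proof} Let $\xi\in X(F)$ be the generic point and let $x_0\in X(k)$. Over an algebraically closed field, the Chow group of zero-cycles of degree zero is divisible. Hence $\xi-x_0$ is divisible by 2 in $CH_0(X_{F'})$ for some finite extension $F'/F$. After enlarging $F'$ we may assume that the extension comes from a morphism $X'\to X$ with $X'$ smooth and projective. Its graph $\Gamma$ then satisfies
$$
\Gamma=X'\times x_0+2\Gamma_1+\Gamma_2\quad\mbox{in } CH_d(X'\times X),
\leqno(1.2)
$$
where no component of $\Gamma_2$ dominates $X'$.

By pull-back, product and push-forward in Chow groups with coefficients \cite{Ro}, a class in $CH_d(X'\times X)$ defines a map $H^d_{nr}(F')\to H^d_{nr}(F)$. A prime cycle $W$ acts by zero unless it dominates $X$. If it does, it sends $\beta$ to $\Cor_{k(W)/F}(\beta|_W)$, where $\beta|_W$ is obtained by evaluating $\beta$ at the image in $X'$ of the generic point of $W$. If $W$ does not dominate $X'$, the residue field of that image has cohomological dimension less than $d$, so $\beta|_W=0$. Therefore the right side of (1.2) acts by zero. The left side acts by $\Cor_{F'/F}$.

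\head{Corollary 1.3} Fix $d\geq 1$. Suppose that $\Cor:H^d_{nr}(F')\to H^d_{nr}(F)$ is surjective for every quadratic extension of function fields in $d$ variables over $k$. Then $H^d_{nr}(F)=0$ for all such fields $F$.

\head{Proof} By Theorem 1.1 we may assume that $F$ has a smooth projective model. Take $F'$ as in Proposition 1.2. We may enlarge it and assume it normal over $F$. Then $F'/F$ is an extension of odd degree followed by a tower of quadratic extensions. The corestriction is therefore both surjective and zero.

\sect{\S 2 Hypersurface sections with prescribed divisor classes modulo 2}

Let $X$ be a smooth projective variety over $k$ with a very ample sheaf $\mathcal O(1)$. For a reduced curve $Z\subset X$, possibly disconnected or empty, let $P_m$ be the affine space $H^0(X,\mathcal I_Z(m))$. For $f\in P_m$ let $T_f\subset X$ be its zero scheme.

\head{Lemma 2.1} Let $Y\subseteq X$ be a smooth irreducible closed subvariety. Suppose that $\dim(Y\cap Z)\leq\dim Y-2$, and that $Z$ has embedding dimension less than $\dim Y$ at its singular points. For large $m$ and general $f\in P_m$, the hypersurface $T_f$ is transversal to $Y$.

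\head{Proof} Take $m$ such that $\mathcal I_Z(m-1)$ is globally generated. Failure of transversality at a given point outside $Z$ imposes $\dim Y+1$ linear conditions on $f$. At a smooth point of $Z$ it imposes at least $\dim Y-1$ conditions, and at a singular point at least one. In each case this exceeds the dimension of the set of such points of $Y$.

\vspace{5mm}
For the rest of this section, let $\pi:X'\to X$ be a double cover branched along a smooth divisor $B$, possibly empty. Let $Y_1,\ldots,Y_s\subseteq X$ be distinct smooth irreducible threefolds transversal to $B$. Let $Y_i'$ be a connected component of $\pi^{-1}(Y_i)$, so that $Y_i'\to Y_i$ has degree 1 or 2.

Call a curve $Z\subset X$ \emph{admissible} if it is smooth and has no component in $B$. For such a curve and large $m$, Lemma 2.1 gives a dense open subset $P\subseteq P_m$ over which $T_f$ is transversal to all $Y_i$ and all $Y_i\cap B$. For $f\in P$, the preimage $S_{i,f}$ of $T_f$ in $Y_i'$ is a smooth ample surface. The cohomology groups of these surfaces form local systems on $P$.

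\head{Theorem 2.2} Assume (T). Every admissible curve is contained in an admissible curve $Z$ such that the following holds for all large even $m$ and every $P$ as above. Let $f_0\in P(k)$, and let $\gamma_i\in H^2(S_{i,f_0})$ be classes whose Gysin images in $H^4(Y_i')$ are algebraic. Then there are a point $f\in P(k)$ and an \'etale path in $P$ from $f_0$ to $f$ which carries every $\gamma_i$ to a divisor class in $H^2(S_{i,f})$.

\vspace{5mm}
We first study the monodromy, for which (T) is not needed. Choose a finite field $\ff_q$ over which all data are defined, and put $\Pi=\pi_1(P,f_0)$, the geometric fundamental group. It acts semisimply on $H_i=H^2(S_{i,f_0},\q_2(1))$ by \cite{De2} 3.4.1. So there is an orthogonal decomposition
$$
H_i=H_i^\Pi\oplus V_i^+\oplus V_i^-,
\leqno(2.1)
$$
where the signs refer to the covering involution. If $Y_i'\to Y_i$ has degree 1, we omit $V_i^-$. We denote the spaces $V_i^\pm$ collectively by $V_\nu$. They come from orthogonal lisse sheaves of weight zero over $\ff_q$.

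\head{Lemma 2.3} Let $Z_i'$ be the preimage of $Z$ in $Y_i'$, and let $C_1,\ldots,C_t$ be its irreducible components of dimension one. The map
$$
H^2(Y_i',\q_2(1))\oplus\bigoplus_j\q_2\cdot C_j\longrightarrow H_i
$$
has image $H_i^\Pi$, and it is injective for large $m$.

\head{Proof} We drop the index $i$ and the Tate twists, and write $S=S_{f_0}$. The image is clearly invariant. Let $\mathcal S\to P$ be the family of the surfaces $S_f$. Its Leray spectral sequence degenerates (\cite{De1} and \cite{De2} 4.1.1), so $H^2(\mathcal S,\q_2)$ maps onto $H^\Pi$.

The part $\mathcal S^0$ of $\mathcal S$ lying over $Y'\smallsetminus Z'$ is open in a vector bundle $\mathcal V$ over $Y'\smallsetminus Z'$. Since $Z'$ has codimension at least two, $H^2(\mathcal V,\q_2)=H^2(Y',\q_2)$. The cokernel of $H^2(\mathcal V,\q_2)\to H^2(\mathcal S^0,\q_2)$ embeds in $H^3_{\mathcal V\smallsetminus\mathcal S^0}(\mathcal V,\q_2)$, which has weights $\geq 3$. The image of $H^\Pi$ in $H^2(S\smallsetminus Z',\q_2)$ is pure of weight 2, so it lies in the image of $H^2(Y',\q_2)$. The kernel of the restriction from $S$ to $S\smallsetminus Z'$ is spanned by the $C_j$. This proves the first claim.

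Let $L$ be the pull-back of $\mathcal O(1)$ to $Y'$. On $S$ we have
$$
h\cdot h'=m\,(L\cdot h\cdot h'),\qquad C_j^2=2p_a(C_j)-2-K_{Y'}\cdot C_j-m\,(L\cdot C_j)
$$
for $h,h'\in H^2(Y',\q_2)$. The numbers $h\cdot C_j$, and $C_j\cdot C_{j'}$ for $j\neq j'$, do not depend on $S$. The Gram determinant is thus a polynomial in $m$, with non-zero leading coefficient by hard Lefschetz. This proves the second claim.

\head{Lemma 2.4} Every admissible curve is contained in an admissible curve $Z$ such that, for all large even $m$, each $V_\nu$ has odd dimension at least 5.

\head{Proof} The Euler characteristic of $Y_i\cap T_f$ is
$$
e=mL\cdot(c_2(Y_i)+mK_{Y_i}\cdot L+m^2L^2),
$$
where now $L=\mathcal O(1)|_{Y_i}$. It is even and grows like $m^3$. The Euler characteristic of the anti-invariant cohomology of $S_{i,f}$ is $e$ minus that of the smooth projective curve $Y_i\cap B\cap T_f$. So it too is even and grows like $m^3$. The Betti numbers in degrees $\neq 2$ are independent of $m$, and by Poincar\'e duality they contribute even numbers. Hence $H_i^\pm$ has even dimension, tending to infinity with $m$.

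By Lemma 2.3 it remains to make the dimensions of the spaces $(H_i^\Pi)^\pm$ odd. These dimensions are
$$
\dim H^2(Y_i',\q_2)^++a_i\qquad\mbox{and}\qquad\dim H^2(Y_i',\q_2)^-+b_i .
$$
Here $a_i$ is the number of components of $Z$ contained in $Y_i$, and $b_i$ is the number of those whose preimage in $Y_i'$ is reducible.

Suppose that $Y_i'\to Y_i$ has degree 2. Its fibres are a three-dimensional family of subschemes of length 2, and each imposes four conditions on a pair of very ample divisors. So a general complete intersection curve in $Y_i'$ contains no fibre, and maps isomorphically onto a smooth curve in $Y_i$. Adding that curve to $Z$ raises $a_i$ and $b_i$ by one. In either degree, adding a general complete intersection curve of $Y_i$ raises only $a_i$. These curves can be taken disjoint from $Z$, and not contained in $B$ or in any other $Y_j$. So we can adjust all the parities.

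\head{Proposition 2.5} For $Z$ as in Lemma 2.4 and large even $m$, the image of $\Pi$ is open in $\prod_\nu O(V_\nu)$.

\head{Proof} Fix an embedding $\overline{\q}_2\subset\mathbb C$, and let $Q$ run over the powers of $q$. For $V_\nu=V_i^\pm$ define a function $\chi_\nu$ on $X(\ff_Q)$ which vanishes outside $Y_i\smallsetminus Z$. On $Y_i\smallsetminus Z$ it is 1 for the sign $+$. For the sign $-$, it is one less than the number of $\ff_Q$-points of $Y_i'$ above the given point. For $f\in P_m(\ff_Q)$ put
$$
\varepsilon_x(f)=1_{f(x)=0}-Q^{-1},\qquad \xi_\nu(f)=Q^{-1}\sum_{x\notin Z}\chi_\nu(x)\,\varepsilon_x(f).
$$
We regard these as random variables for the uniform measure on $P_m(\ff_Q)$.

If $\mathcal I_Z(m-7)$ is globally generated, any eight points outside $Z$ impose independent conditions on $P_m$. Then any eight of the $\varepsilon_x$ are independent. They have mean zero, and $E(\varepsilon_x^j)=Q^{-1}+O(Q^{-2})$ for $2\leq j\leq 8$.

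Expand a product of $j\leq 8$ of the $\xi_\nu$, and sort the terms according to which points coincide. A partition with a block of size one contributes zero to the mean, and a partition with $b$ blocks contributes $O(Q^{2b-j})$. So only the pairings survive as $Q\to\infty$. By the Lang--Weil estimate, $Q^{-3}\sum_x\chi_\nu(x)\chi_\mu(x)$ tends to 1 for $\nu=\mu$ and to 0 otherwise. Hence
$$
E(\xi_\nu)=0,\quad E(\xi_\nu^2)\to 1,\quad E(\xi_\nu^8)\to 105,\quad E(\xi_\nu^2\xi_\mu^2)\to 1\ \ (\nu\neq\mu).
\leqno(2.2)
$$

For $f\in P(\ff_Q)$ let $t_\nu(f)$ be the trace of Frobenius on $V_\nu$. It is real and bounded by $\dim V_\nu$. The traces on $(H_i^\Pi)^\pm$, and on the cohomology of $S_{i,f}$ in degrees $\neq 2$, do not depend on $f$. The trace formula therefore gives $\xi_\nu=t_\nu+c_\nu(Q)$ on $P(\ff_Q)$, with $c_\nu(Q)$ independent of $f$.

By \cite{De2} 3.3.1, the average over $P(\ff_Q)$ of the trace of a lisse sheaf $W$ of weight zero equals the trace of Frobenius on the coinvariants $W_\Pi$, up to $O(Q^{-1/2})$. Along a suitable sequence of $Q$ the latter tends to $\dim W_\Pi$. In particular the average of $t_\nu$ tends to zero. So does the average of $\xi_\nu$ over $P(\ff_Q)$, by (2.2) and Cauchy--Schwarz, because the complement of $P$ has measure $O(Q^{-1})$. Thus $c_\nu(Q)\to 0$. The integrands in the last two limits of (2.2) are non-negative, and we conclude that
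$$
\dim(V_\nu^{\otimes 8})^\Pi\leq 105,\qquad\dim(V_\nu^{\otimes 2}\otimes V_\mu^{\otimes 2})^\Pi\leq 1\quad(\nu\neq\mu).
\leqno(2.3)
$$

We now use the theorem of Guralnick and Tiep (\cite{GT} Theorem 1.4): in characteristic zero and for $\dim V\geq 5$, a closed subgroup of $O(V)$ with reductive identity component contains $SO(V)$, provided it has the same invariants in $V^{\otimes 8}$ as $O(V)$. That space of invariants has dimension 105. So the Lie algebra $\mathfrak g$ of the Zariski closure of the image of $\Pi$ maps onto each simple Lie algebra $\mathfrak{so}(V_\nu)$, and hence is semisimple.

If two of these projections had the same kernel, then $\wedge^2V_\nu\cong\wedge^2V_\mu$ as $\Pi$-modules. Together with the product of the two quadratic forms this would contradict (2.3). Therefore $\mathfrak g=\prod_\nu\mathfrak{so}(V_\nu)$. The image of $\Pi$ is a compact 2-adic Lie group whose Lie algebra has algebraic hull $\mathfrak g$. That Lie algebra contains $[\mathfrak g,\mathfrak g]=\mathfrak g$, so the image is open.

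\head{Proof of Theorem 2.2} Take $Z$ as in Lemma 2.4, and write $\iota:S_{i,f_0}\hookrightarrow Y_i'$ for the inclusion. Its complement $A$ is an affine threefold, so $H^4(A,\z_2)=0$. Hence $\iota_*$ is surjective on $H^2$ with $\z_2$-coefficients, and every class in $H^3(A)$ lifts to $H^3(A,\z_2)$.

Let $c$ be a one-cycle with class $\iota_*\gamma_i$ modulo 2. Choose an integral class $w_0$ with $\iota_*w_0=cl(c)$. Modulo 2, the class $\gamma_i-w_0$ is the residue of a class in $H^3(A)$, and we may lift that class. So $\gamma_i$ lifts to a class
$$
\tilde\gamma_i\in H^2(S_{i,f_0},\z_2(1))\qquad\mbox{with}\qquad\iota_*\tilde\gamma_i=cl(c).
$$

Write its image in $H_i$ as $u_i+v_i^++v_i^-$ according to (2.1). By Lemma 2.3, $u_i$ is the sum of a divisor class supported on $Z_i'$ and the restriction of some $h\in H^2(Y_i',\q_2(1))$. The map $\iota_*$ kills $V_i^\pm$, so $L\cdot h$ is algebraic. By hard Lefschetz, $h$ is fixed by a power of Frobenius. Hence the same is true of $u_i$, on every fibre over $P(k)$.

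Let $\Lambda_i\subset H_i$ be the lattice of integral classes. For $V_\nu=V_i^\pm$, the set $N_\nu=v_i^\pm+(2\Lambda_i\cap V_\nu)$ is open in $V_\nu$, so it contains an anisotropic vector $v$. Since $v^\perp$ has even dimension, $SO(v^\perp)$ has elements $g_\nu$ arbitrarily close to 1 without the eigenvalue 1. Regarded as an element of $SO(V_\nu)$, such a $g_\nu$ fixes exactly the line through $v$.

Every element of $SO(V_\nu)$ fixes a non-zero vector, because $\dim V_\nu$ is odd. So all elements near $g_\nu$ fix exactly one line, which varies continuously and therefore meets $N_\nu$. By Proposition 2.5 we may assume that $(g_\nu)$ lies in the image of $\Pi$.

Consequently there is a non-empty open subset of the arithmetic fundamental group all of whose elements fix a vector in each $N_\nu$. By Chebotarev's theorem it contains a Frobenius element. This gives a point $f\in P(k)$, a path from $f_0$ to $f$, and integral classes $w_i\equiv\tilde\gamma_i\pmod 2$ whose transports to $H^2(S_{i,f},\q_2(1))$ are fixed by a power of Frobenius.

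By (T) these transports lie in $NS(S_{i,f})\otimes\q_2$. The quotient of $H^2(S_{i,f},\z_2(1))$ by $NS(S_{i,f})\otimes\z_2$ is the Tate module of the Brauer group, and is torsion-free. So the transport of $w_i$ lies in $NS(S_{i,f})\otimes\z_2$, and that of $\gamma_i$ is a divisor class.

\sect{\S 3 The norm principle, and the vanishing of unramified cohomology}

Let $D$ be a simple normal crossing divisor on a smooth variety $X$ of dimension $d$. Its \emph{strata} are the connected components of the intersections of its components, including $X$ itself. For a stratum $Y$, let $Y^0$ be the complement in $Y$ of all smaller strata. A class $\alpha\in H^d(X\smallsetminus D)$ has iterated residues $\alpha_Y\in H^{\dim Y}(Y^0)$. With coefficients $\z/2$ they do not depend on an ordering of the components.

The Leray spectral sequence of $X\smallsetminus D\hookrightarrow X$ reads
$$
E_2^{a,b}=\bigoplus_{\mathrm{codim}\,Y=b}H^a(Y)\ \Longrightarrow\ H^{a+b}(X\smallsetminus D).
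\leqno(3.1)
$$
Let $\Fil^\bullet$ be the associated filtration. If $\alpha\in\Fil^aH^d$ has leading term represented by $(c_Y)\in E_2^{a,d-a}$, then
$$
\alpha_Y=c_Y|_{Y^0}\qquad\mbox{for }\dim Y=a.
\leqno(3.2)
$$
Indeed, once the smaller strata are removed, the iterated residue is the edge map to the top row.

\head{Theorem 3.1} Assume (T), and let $d\geq 3$. Suppose that $H^e_{nr}(E)=0$ for all function fields $E$ in $e$ variables over $k$ with $3\leq e<d$. Then
$$
\Cor:H^d_{nr}(F')\longrightarrow H^d_{nr}(F)
$$
is surjective for every quadratic extension $F'=F(\sqrt g)$ of function fields in $d$ variables over $k$.

\vspace{5mm}
Fix $\alpha\in H^d_{nr}(F)$. We may replace $F$ by an extension of odd degree. By Theorem 1.1 we may therefore assume the following: $F=k(X)$ with $X$ smooth and projective, there is a simple normal crossing divisor $D$ outside of which $g$ is a unit, and $\alpha$ comes from a class in $H^d(X\smallsetminus D)$. We call that class $\alpha$ as well.

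Let $B\subseteq D$ be the union of the components along which $g$ has odd order. If we blow up the intersection of two components of $B$, they become disjoint, and $g$ has even order along the exceptional divisor. So we may assume that $B$ is smooth.

The normalization $\pi:X'\to X$ of $X$ in $F'$ is then smooth, and $D'=\pi^{-1}(D)_{red}$ has simple normal crossings. For a stratum $Y$ of $D$ put $Y'=\pi^{-1}(Y)_{red}$. If $Y\subseteq B$, then $Y'=Y$. Otherwise $Y'\to Y$ is a double cover, possibly split, branched along $Y\cap B$.

\head{Lemma 3.2} The class $\alpha$ lies in $\Fil^2H^d(X\smallsetminus D)$. Its leading term is represented by divisor classes $c_Y\in H^2(Y)$ on the strata of dimension two.

\head{Proof} Since $\alpha$ is unramified, $\alpha_Y$ is generically zero for every stratum $Y\neq X$. The map $H^a(Y)\to H^a(k(Y))$ is injective for $a\leq 1$, and has kernel $\mathrm{Pic}(Y)/2$ for $a=2$. Now apply (3.2) for $a=0,1,2$.

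\vspace{5mm}
On each two-dimensional stratum $Y\not\subseteq B$, represent $c_Y$ by a general smooth very ample curve. These curves are pairwise disjoint, so their union is admissible. Let $Y_1,\ldots,Y_s$ be the three-dimensional strata not contained in $B$, and choose a connected component $Y_i'$ above each $Y_i$. Enlarge our curve to a curve $Z$ as in Theorem 2.2, and let $m$ be large and even.

By Lemma 2.1 there is a dense open subset $P\subseteq P_m$ such that, for $f\in P$, the hypersurface $T_f$

\smallskip
(i) is transversal to all strata of dimension $\geq 3$,

(ii) is transversal to the two-dimensional strata contained in $B$, and

(iii) contains no two-dimensional stratum.
\smallskip

\noi Put $T_f'=\pi^{-1}(T_f)$, $U_f=X\smallsetminus(D\cup T_f)$ and $U_f'=\pi^{-1}(U_f)$.

The divisor $D'\cup T_f'$ has simple normal crossings outside a closed set of dimension at most one. Its strata $W$ of dimension $\geq 2$ are the components of the $Y'$ with $\dim Y\geq 2$, and of the $Y'\cap T_f'$ with $\dim Y\geq 3$. All of them are smooth and projective. Let $W^0\subseteq W$ be the complement of the components of $D'\cup T_f'$ not containing $W$. It lies in the normal crossing locus, so a class $\beta\in H^d(U_f')$ has iterated residues $\beta_W\in H^{\dim W}(W^0)$.

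For a two-dimensional stratum $W$ of $D'$ above $Y$, put $c'_W=c_Y$ if $Y\subseteq B$, and $c'_W=0$ otherwise. These are divisor classes independent of $f$.

\head{Lemma 3.3} For every $f\in P(k)$ there are classes $\beta\in H^d(U_f')$ and $\gamma_i\in H^2(S_{i,f})$ with the following properties.

\smallskip
(a) $\Cor\,\beta=\alpha|_{U_f}$.

(b) $\beta_W=c'_W|_{W^0}$ for the two-dimensional strata $W$ of $D'$.

(c) $\beta_W=\gamma_i|_{W^0}$ for $W=S_{i,f}$.

(d) The Gysin image of $\gamma_i$ in $H^4(Y_i')$ is algebraic.

\head{Proof} Consider (3.1) for the open immersions $U_f\subset X\smallsetminus T_f$ and $U_f'\subset X'\smallsetminus T_f'$. All strata are now affine, so $E_2^{a,b}=0$ for $a+b>d$ by Artin's vanishing theorem. Hence $\Fil^a/\Fil^{a+1}$ on $H^d$ is a quotient of $E_2^{a,d-a}$.

The trace for $U_f'\to U_f$ induces a morphism between the two spectral sequences. By (1.1), applied at the generic points of the strata, it is given on $E_2$ by the traces for the maps $Y'\to Y$. The trace $\pi_*\z/2\to\z/2$ on a stratum $Y$ of dimension $a$ has cokernel supported in dimension less than $a$. So $H^a(Y'\smallsetminus T_f')\to H^a(Y\smallsetminus T_f)$ is surjective, again by Artin's theorem. It follows that
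$$
\Cor:\Fil^3H^d(U_f')\longrightarrow\Fil^3H^d(U_f)
\leqno(3.3)
$$
is surjective.

Choose $\beta_2\in\Fil^2H^d(U_f')$ with leading term $(c'_W)$. For $Y\not\subseteq B$ the class $c_Y$ vanishes on $Y\smallsetminus T_f$, because $T_f$ contains $Z$. Hence $\alpha|_{U_f}-\Cor\,\beta_2$ lies in $\Fil^3$. By (3.3) it equals $\Cor\,\beta_3$ for some $\beta_3\in\Fil^3$. The class $\beta=\beta_2+\beta_3$ satisfies (a), and it satisfies (b) by (3.2).

Now fix $i$. Let $W=Y_i'$, $S=S_{i,f}$ and $\Delta=W\smallsetminus W^0$. The class $\beta_W\in H^3(W^0)=H_3(W^0)$ has a boundary $\delta\in H_2(\Delta)$, which maps to zero in $H_2(W)$. By (b), $\delta$ is generically zero on the components of $\Delta$ other than $S$. So it comes from $H_2(S\cup C)$ for a closed curve $C$ lying in those other components.

The group $H_2(S\cup C)$ is generated by $H_2(S)=H^2(S)$ and the fundamental classes of the components of $C$. Thus $\delta$ is the sum of a class $\gamma_i\in H^2(S)$ and the class of a one-cycle on $C$. Restriction to $S^0$ gives (c), and push-forward to $W$ gives (d).

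\head{Proof of Theorem 3.1} By generic base change \cite{De3} we may shrink $P$ so that the cohomology groups of $U_f$, of $U_f'$ and of the open strata $W^0$ of dimension $\geq 2$ form local systems on $P$. The restriction, corestriction and residue maps between them are morphisms of local systems. The classes $\alpha$ and $c'_W$ give global sections.

Choose $f_0\in P(k)$ and apply Lemma 3.3 to it. By (d) and Theorem 2.2, there is a path to a point $f\in P(k)$ which carries all $\gamma_i$ to divisor classes. Transport $\beta$ along the same path. This preserves (a), (b) and (c). We obtain a class $\beta\in H^d(U_f')$ with $\Cor\,\beta=\alpha|_{U_f}$.

We claim that $\beta_W$ is generically zero for every two-dimensional stratum $W$ of $D'\cup T_f'$. For the strata of $D'$ this follows from (b), and for the $S_{i,f}$ from (c). Any other $W$ lies above a surface $Y\cap T_f$ with $\dim Y=3$. Either $Y\subseteq B$ and $W$ is the only stratum above this surface, or $Y=Y_i$ splits and $W$ is the conjugate of $S_{i,f}$. In both cases $W$ maps isomorphically to $Y\cap T_f$. The claim then follows from (1.1), since $\alpha$ is unramified.

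Let $W$ be a stratum of dimension $e\geq 3$, and suppose that the iterated residues on all strata of dimension $e-1$ are generically zero. The points of codimension one on $W$ lie in the normal crossing locus. So $\beta_W$ has zero residue at all of them. As $W$ is smooth and projective, $\beta_W$ defines an element of $H^e_{nr}(k(W))$. For $e<d$ this group is zero by hypothesis.

By induction on $e$ we reach $W=X'$. Thus $\beta$ defines an element of $H^d_{nr}(F')$ with corestriction $\alpha$.

\head{Corollary 3.4} Theorem 0.1 holds.

\head{Proof} The case $r=1$ follows from Theorem 3.1 and Corollary 1.3 by induction on $d$. The hypothesis of Theorem 3.1 is empty for $d=3$.

For a function field $E$ in $a$ variables over $k$, the sequence
$$
0\to H^a(E,\z/2^r)\to H^a(E,\z/2^{r+1})\to H^a(E,\z/2)\to 0
\leqno(3.4)
$$
is exact. On the left this follows from Voevodsky's theorem \cite{V} that $H^{a-1}(E,\z/2)$ is generated by symbols. On the right it follows from $cd(E)=a$. The sequence is compatible with residues, so induction on $r$ gives the general case.

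\head{Remark 3.5} The prime 2 is needed for Theorem 2.2. For a cyclic cover of odd prime degree $\ell$, the non-trivial characters of the covering group are not self-dual. The corresponding local systems are not orthogonal, and Frobenius is not forced to have a fixed vector. Our argument therefore gives no information for odd $\ell$.

\sect{\S 4 Exactness of the Kato complex and higher Chow groups of one-cycles}

For every variety $W$ over $k$ there is a niveau spectral sequence \cite{BO}
$$
E^1_{a,b}=\bigoplus_{x\in W_a}H^{a-b}(k(x))\ \Longrightarrow\ H_{a+b}(W).
$$
It is concentrated in the region $0\leq b\leq a$, and its row $b=0$ is (0.1). The edge maps $\epsilon:H_a(W)\to KH_a(W)$ commute with proper push-forwards and with localization sequences (\cite{JS} \S2). They are surjective for $a\leq 2$, and there is an exact sequence
$$
H_3(W)\stackrel{\epsilon}{\longrightarrow}KH_3(W)\longrightarrow CH_1(W)/2\longrightarrow H_2(W).
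\leqno(4.1)
$$

We also need the following result.

\head{Theorem 4.1} (Schoen \cite{Sc}) Assume (T), and let $Y$ be smooth and projective of dimension $e$ over $k$. Every class in $H^{2e-2}(Y,\z_2(e-1))$ which is fixed by a power of Frobenius lies in the image of $CH_1(Y)\otimes\z_2$.

\head{Lemma 4.2} Assume (T). Let $X$ be connected, smooth and projective of dimension $d\geq 4$, and let $D\subset X$ be a simple normal crossing divisor. Suppose that Theorem 0.2 holds for $r=1$ in all dimensions less than $d$. Then there is a smooth ample hypersurface $T\subset X$ such that
$$
\epsilon:H_a(D\smallsetminus T)\longrightarrow KH_a(D\smallsetminus T)
$$
is surjective for all $a$.

\head{Proof} Let $Y\neq X$ be a stratum. By hypothesis and (4.1), $CH_1(Y)/2$ injects into $H_2(Y)$, and in particular it is finite.

On each three-dimensional stratum choose finitely many curves generating this group. By the moving lemma we can arrange that curves chosen on different strata are disjoint. Their union $Z$ has embedding dimension at most 3. By Lemma 2.1 there is an ample hypersurface $T\supset Z$ which is transversal to all strata of dimension $\geq 4$, including $X$.

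We claim that $CH_1(Y\smallsetminus T)/2=0$ for every stratum $Y\neq X$ of dimension $e\geq 3$. For $e=3$ this holds by the choice of $Z$. For $e\geq 4$, weak Lefschetz shows that the Gysin map
$$
H^{2e-4}(Y\cap T,\z_2(e-2))\longrightarrow H^{2e-2}(Y,\z_2(e-1))
$$
is bijective. By Theorem 4.1, every one-cycle on $Y$ therefore has the same class in $H_2(Y)$ as a one-cycle on $Y\cap T$. As $CH_1(Y)/2$ injects into $H_2(Y)$, the claim follows.

Next, $\epsilon$ is surjective in all degrees $a$ for each $Y\smallsetminus T$ with $Y\neq X$. For $a\leq 2$ this always holds. For $a=3$ it follows from the claim and (4.1). For $4\leq a\leq\dim Y$, the group $KH_a(Y\smallsetminus T)$ vanishes, since $KH_a(Y)$ and $KH_{a-1}(Y\cap T)$ vanish by hypothesis.

Call a variety $W$ of pure dimension $e$ \emph{good} if $H_a(W)=KH_a(W)=0$ for $a<e$ and $H_e(W)\to KH_e(W)$ is surjective. Each $Y\smallsetminus T$ is smooth and affine, so it is good by Artin's theorem and the preceding paragraph.

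Suppose that $W=W_1\cup W_2$ is a union of closed subvarieties, that $W_1$ and $W_2$ are good of dimension $e$, and that $W_1\cap W_2$ is empty or good of dimension $e-1$. The Mayer--Vietoris sequences give the required vanishing for $W$. They also give an exact sequence
$$
H_e(W_1)\oplus H_e(W_2)\to H_e(W)\to H_{e-1}(W_1\cap W_2)\to 0,
$$
together with its counterpart for $KH$. So $W$ is good. By induction on the dimension and the number of components, $D\smallsetminus T$ is good. This proves the lemma.

\head{Proof of Theorem 0.2} By (3.4) we may take $r=1$. We may assume $X$ connected, and we argue by induction on $d=\dim X$. The case $a=d$ is Theorem 0.1. So let $3\leq a<d$ and $y\in KH_a(X)$.

The class $y$ vanishes on a dense open subset. For smooth $X$ one has $KH_a(X)=H^{d-a}_{Zar}(X,\mathcal H^d)$, where $\mathcal H^d$ is the Bloch--Ogus sheaf. So there is a pull-back along the alteration of Theorem 1.1. It is injective, because its composite with the push-forward is multiplication by the degree (see \cite{Ro}, or the proof of \cite{Ja} 6.13). We may therefore assume that $y$ comes from $KH_a(D)$ for a simple normal crossing divisor $D$.

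Take $T$ as in Lemma 4.2. The restriction of $y$ to $X\smallsetminus T$ comes from $H_a(D\smallsetminus T)$, and hence from $H_a(X\smallsetminus T)$. The last group is zero, since $X\smallsetminus T$ is smooth and affine and $a<d$. So $y$ comes from $KH_a(T)$, which vanishes by induction.

\head{Proof of Corollary 0.3} Let $X$ be smooth of dimension $d\geq 1$, and let $\rho:X_{\acute et}\to X_{Zar}$ be the change of topology. By \cite{V} and \cite{GL}, the motivic complex $\z/n(d-1)$ is $\tau_{\leq d-1}R\rho_*\z/n(d-1)$. Since $R^j\rho_*\z/n=0$ for $j>d$, we obtain an exact sequence
\begin{multline*}
KH_{i+3}(X,\z/n)\to CH_1(X,i;\z/n)\\
\to H^{2d-2-i}(X,\z/n(d-1))\to KH_{i+2}(X,\z/n).
\end{multline*}
The first statement follows from Theorem 0.2. In particular, the groups are finite for smooth projective $X$.

For general $X$ we use induction on the dimension. By the localization sequence, finiteness for a variety is equivalent to finiteness for any dense open subset. By Theorem 1.1, each component of $X$ has a dense open subset $U$ with a finite flat cover $U'\to U$ of odd degree, where $U'$ is open in a smooth projective variety. The groups for $U'$ are finite, and those for $U$ are direct summands of them.

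\head{Proof of Corollary 0.4} By \cite{OVV} one has $I^j(F)/I^{j+1}(F)\cong H^j(F)$. These groups vanish for $j>d$, and $\bigcap_jI^j(F)=0$ by the Arason--Pfister theorem. Hence $I^d(F)\cong H^d(F)$. A form which is hyperbolic over all the completions corresponds to an unramified class, and that class is zero by Theorem 0.1. Finally, an isotropic Pfister form is hyperbolic.

\end{document}
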